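\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\Sbar}{\overline{\mathbb{S}}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Cyl}{Cyl}

\begin{document}
\title[Generalized manifolds with and without normal invariants]
{Generalized manifolds with and without normal invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be an oriented closed generalized $n$-manifold, $n\ge5$.
Hegenbarth and Repov\v{s} identified the set $\NN(X)$ of bordism classes
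of degree one normal maps with $H_n(X;\LL^+)$. They started from the
Ferry--Pedersen reduction of the Spivak fibration, whose existence has
since been put in doubt. We compute $\NN(X)$ without assuming any
reduction. We then prove that $\NN(X)$ is nonempty for all $X$ of
dimension $n$ and Quinn index $I$ if and only if $n\le2p$ for every prime
$p$ dividing $I$. In particular, the Ferry--Pedersen theorem fails in every
dimension $n\ge7$. To obtain the examples we prove the existence theorem
of Bryant, Ferry, Mio and Weinberger with no reducibility hypothesis.
\end{abstract}
\maketitle

\section{Introduction}\label{s1}

We fix an integer $n\ge5$. A {\it generalized $n$-manifold} is a Euclidean
neighborhood retract (ENR) $X$ with
$H_*(X,X\setminus\{x\})\cong H_*(\RR^n,\RR^n\setminus\{0\})$ for all $x\in X$.
Our generalized manifolds are compact, connected and oriented, and our
Poincar\'e complexes are finite, connected and oriented. We write $\LL$
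for the $4$-periodic quadratic surgery spectrum and $\LL^+$ for its
$1$-connective cover. On compact ENR's, Steenrod homology agrees with
the usual homology of a spectrum, so we do not distinguish them.

Let $\NN(X)$ be the set of normal bordism classes of degree one normal maps
$f:M\to X$ from closed topological manifolds. It is nonempty exactly when
the Spivak fibration $\nu_X$ has a $TOP$-reduction. The starting point of
this paper is the following result.

\begin{theorem}[Hegenbarth--Repov\v{s} {\cite[Theorem 1.2]{HR}}]\label{HR}
Let $X$ be a generalized $n$-manifold and let $f_0:M_0\to X$ be a degree
one normal map. Then the normal invariant map
$t:\NN(X)\to H_n(X;\LL^+)$ based at $f_0$ is a bijection.
\end{theorem}

In \cite{HR} this is stated for every $X$, with $f_0$ supplied by Ferry and
Pedersen~\cite[Theorem 16.6]{FP}. However, Hebestreit, Land, Weiss and
Winges~\cite{HLWW} found Poincar\'e complexes $P$ with no $TOP$-reduction
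whose periodic total surgery obstruction $\bar s(P)$ vanishes. Hence the
Ferry--Pedersen theorem is incompatible with the assertion of Bryant,
Ferry, Mio and Weinberger~\cite{BFMW} that every $P$ with $\bar s(P)=0$
is homotopy equivalent to a generalized manifold. The
erratum~\cite{Err} retains that assertion when $\nu_P$ is reducible.
The Ferry--Pedersen theorem was expected to be false, but this was left
open (cf.\ \cite[Section 3]{HLWW} and Land and
Volpe~\cite[Introduction]{LV}).

Our first result replaces Theorem~\ref{HR} by a statement which needs no
base point. Let $I(X)\in1+8\ZZ$ be the index of Quinn~\cite{Q87}, let
$\deg:H_n(X;\LL)\to H_n(X;L_0(\ZZ))=\ZZ$ be the edge homomorphism, and let
$\sigma^c$ be the surgery obstruction controlled over $X$.

\begin{theorem}\label{A}
For every generalized $n$-manifold $X$, $n\ge5$, the map $\sigma^c$ is a
bijection
\[
\sigma^c:\NN(X)\longrightarrow\{z\in H_n(X;\LL)\mid I(X)+8\deg z=1\}.
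\]
For any base point $f_0\in\NN(X)$ one has $\sigma^c=\sigma^c(f_0)+i_*t$,
where $i:\LL^+\to\LL$ is the canonical map.
\end{theorem}

Both sides can be empty. The next theorem gives the exact range of
dimensions and indices in which the conclusion of \cite{HR} holds.

\begin{theorem}\label{B}
Let $n\ge5$ and $I\in1+8\ZZ$.
\begin{enumerate}
\item[(a)] If $n\le2p$ for every prime $p$ dividing $I$, then every
generalized $n$-manifold $X$ of index $I$ admits a degree one normal map,
and $\NN(X)\cong H_n(X;\LL^+)$.
\item[(b)] If $n\ge2p+1$ for some prime $p$ dividing $I$, then there is a
simply connected generalized $n$-manifold $X$ of index $I$ such that every
map to $X$ from a closed oriented topological $n$-manifold has degree
divisible by $p$. In particular, $\NN(X)=\emptyset$.
\end{enumerate}
\end{theorem}

Taking $I=9$ disproves the Ferry--Pedersen theorem in each dimension
$n\ge7$. Part (b) rests on the following theorem, which removes the
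hypothesis added in \cite{Err}.

\begin{theorem}\label{C}
A Poincar\'e complex $P$ of dimension $n\ge7$, with arbitrary fundamental
group, is homotopy equivalent to a generalized $n$-manifold if and only if
$\bar s(P)=0$.
\end{theorem}

Thus all the complexes of \cite{HLWW} are realized by generalized
manifolds. For $n=6$ the condition $\bar s(P)=0$ implies
reducibility~\cite{Err,HLWW}, so the corrected theorem of \cite{BFMW}
already applies.

The plan is as follows. In Section~\ref{s2} we collect the results which
we quote and construct $\sigma^c$. Theorems~\ref{A} and \ref{B}(a) are
proved in Section~\ref{s3}. In Section~\ref{s4} we cut $P$ into about
$n/4$ reducible pieces, all of whose intersections have dimension at
least $5$. In Section~\ref{s5} we apply controlled surgery to one piece at a
time and pass to a limit. The reductions on different pieces never have
to agree. The examples are constructed in Section~\ref{s6}.

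\begin{remark}
The idea of obtaining a generalized manifold as a limit of controlled
Poincar\'e complexes, by controlled surgery and $UV^k$-approximation, is
that of \cite{BFMW}. Building Poincar\'e complexes from manifold patches
goes back to Jones~\cite{Jo}. According to \cite{HLWW}, Weinberger
suggested that the case of two patches might be simpler than the general
one. Our examples combine the Moore space fibrations of \cite{HLWW} with
the nonrepresentable homology classes of Thom~\cite{Th}. We use neither
\cite[Theorem 16.6]{FP} nor the main theorem of \cite{BFMW}.
\end{remark}

\section{Construction of the map $\sigma^c$}\label{s2}

\subsection*{I. Algebraic surgery}
All $L$-groups have the decoration $h$. An $n$-dimensional {\it normal
space} is a finite polyhedron $Y$ with an oriented stable spherical
fibration $\nu$ and a class $\rho\in\pi_n(Y^\nu)$. Here $Y^\nu$ is the Thom
spectrum, with Thom class in degree $0$. Poincar\'e complexes are normal
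spaces. A degree one normal map of normal spaces is a map covered by a map
of fibrations which preserves $\rho$. We need the following facts
(cf.\ Ranicki~\cite[Chapters 14--19]{Ra92}, K\"uhl, Macko and
Mole~\cite{KMM}, and \cite[Section 2]{HLWW}).

\begin{enumerate}
\item[(A1)] Given a simplicial map $Y\to B$, the desuspended cones of the
cap product maps over the dual cells of $B$ form an $(n-1)$-dimensional
quadratic Poincar\'e cycle $\partial C(Y)$. Its class
$\bar o_B(Y)\in H_{n-1}(B;\LL)$ is obtained by capping $\rho$ with a
characteristic class $\bar o(\nu)\in\LL^1(Y^\nu)$, which is annihilated by
$8$. So $\bar o_B$ is preserved by degree one normal maps over $B$. We put
$\bar o(Y)=\bar o_Y(Y)$.
\item[(A2)] The class $\bar o(\nu)$ is the image of a characteristic class
$o(\nu)\in(\LL^+)^1(Y^\nu)$, which vanishes if and only if $\nu$ has a
$TOP$-reduction. For a Poincar\'e complex $P$ we denote the $S$-dual of
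$o(\nu_P)$ by $o(P)\in H_{n-1}(P;\LL^+)$.
\item[(A3)] There is an exact sequence
\[
H_n(B;\LL)\xrightarrow{A}L_n(\ZZ\pi_1B)\xrightarrow{\partial}
\Sbar_n(B)\to H_{n-1}(B;\LL),
\]
where $\Sbar_n(B)$ is the cobordism group of $(n-1)$-dimensional cycles with
contractible assembly. The class of $\partial C(P)$ is
$\bar s(P)\in\Sbar_n(P)$, and it maps to $\bar o(P)$. A degree one normal map
$f:Y\to P$ of Poincar\'e complexes satisfies
$\partial\sigma(f)=\pm(f_*\bar s(Y)-\bar s(P))$.
\end{enumerate}

\subsection*{II. Controlled topology}
Let $B$ be a compact metric ENR. For spaces mapping to $B$, all sizes are
measured in $B$. A map $U\to V$ is {\it $(\delta,j)$-connected over $B$} if,
for every polyhedral pair $(K,K_0)$ with $\dim K\le j$, every map $K\to V$
with a lift of $K_0$ to $U$ is $\delta$-homotopic rel $K_0$ to a map over
which this lift extends. For $U\to B$ and $j=2$ this is the usual
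$UV^1(\delta)$ condition. A pair is {\it $\delta$-Poincar\'e} if the cap
product maps of the pair and of its boundary are $\delta$-chain
equivalences, for a sufficiently fine triangulation.

These properties, and that of being a $\delta$-equivalence, are preserved by
gluing along subspaces which have them, at the cost of multiplying
$\delta$ by a constant. With the same loss, the definition gives the
following rules for maps $U\xrightarrow{f}V\xrightarrow{g}B$.
\begin{enumerate}
\item[(E1)] If $gf$ is $(\delta,j)$-connected and $g$ is
$(\delta,j+1)$-connected, then $f$ is $(\delta,j)$-connected.
\item[(E2)] If $gf$ and $f$ are $(\delta,j)$-connected, then so is $g$.
\end{enumerate}

We use simply connected controlled surgery in the following form
(cf.\ Quinn~\cite{Q83}, \cite[Section 2]{BFMW}, Pedersen, Quinn and
Ranicki~\cite{PQR}, and Ferry~\cite{Fe}). Given $B$, a bound on dimensions
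and a sufficiently small $\eps>0$, statements (C1)--(C4) hold for all
sufficiently small $\delta>0$, in both the $TOP$ and $PL$ categories.

\begin{enumerate}
\item[(C1)] Gluing of cycles identifies $H_m(B;\LL)$ with the group of
$m$-dimensional quadratic Poincar\'e complexes over $B$ of radius $<\delta$,
modulo cobordisms of radius $<\eps$. This is natural in $B$, and forgetting
control gives $A$.
\item[(C2)] Let $f:M\to V$ be a degree one normal map from an $m$-manifold
to a $\delta$-Poincar\'e pair, which is a $\delta$-equivalence on the
boundary. Its quadratic kernel defines $\sigma_B(f)\in H_m(B;\LL)$. This
class is additive, and it vanishes on the boundary of a normal map to a
$\delta$-Poincar\'e pair. If $m\ge5$, $V\to B$ is $(\delta,2)$-connected and
$\sigma_B(f)=0$, then $f$ is normally bordant rel boundary to an
$\eps$-equivalence.
\item[(C3)] Let $N$ be a closed $(m-1)$-manifold, $m\ge6$, with a
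$(\delta,2)$-connected map to $B$. Every element of $H_m(B;\LL)$ is the
obstruction of a normal bordism from the identity of $N$ to an
$\eps$-equivalence.
\item[(C4)] (The $\pi$-$\pi$ theorem.) Let
$f:(M;\partial_0M,\partial_1M)\to(V;\partial_0V,\partial_1V)$ be a degree one
normal map to a $\delta$-Poincar\'e triad of dimension $\ge6$, which is a
$\delta$-equivalence of pairs on $\partial_0M$ (possibly empty). If $V\to B$
and $\partial_1V\to B$ are $(\delta,2)$-connected, then $f$ is normally
bordant rel $\partial_0M$ to an $\eps$-equivalence of triads.
\end{enumerate}
We also use the uncontrolled versions of (C2) and (C4), due to
Wall~\cite{Wa}. Finally, we need the controlled relative Bestvina--Walsh
theorem of Bryant, Ferry and Mio~\cite{BFM}.
\begin{enumerate}
\item[(C5)] Let $M$ be a compact connected manifold with $\dim M\ge2j+1$,
and let $V$ be a finite polyhedron over $B$. If $f:M\to V$ is
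$(\delta,j)$-connected over $B$, then it is $C_j\delta$-homotopic over $B$,
rel $\partial M$, to a map which is $(\eta,j)$-connected over $V$ for every
$\eta>0$. The constant $C_j$ depends only on $j$.
\end{enumerate}

\subsection*{III. The index and two lemmas}
A generalized manifold $X$ is the cell-like image of a finite polyhedron,
namely a mapping cylinder neighborhood. This polyhedron is
$\delta$-Poincar\'e over $X$ for every $\delta$
(cf.\ Quinn~\cite{Q79,Q83}). Hence (C2) defines
\[
\sigma^c=\sigma_X:\NN(X)\to H_n(X;\LL).
\]

Suppose that $B$ has the homotopy type of an $n$-dimensional Poincar\'e
complex, and that $Y\to B$ is $\delta$-Poincar\'e of degree one. The product
of the $E_8$-form with the symmetric complex of $Y$ is a controlled
quadratic Poincar\'e complex. Using (C1), put
\begin{equation}\label{index}
I(Y)=\deg\,[E_8\otimes C(Y)]\in\ZZ.
\end{equation}
This local signature is $1$ for manifolds, and it is invariant under
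controlled Poincar\'e bordism. For a degree one normal map $f:Y'\to Y$ of
such spaces, $C(Y')$ is the sum of $C(Y)$ and the symmetrized kernel.
Symmetrization followed by the product with $E_8$ is multiplication by $8$
on $L_0(\ZZ)$, so
\begin{equation}\label{eight}
I(Y')=I(Y)+8\deg\sigma_B(f).
\end{equation}
For $Y=B=X$ the degree can be computed over any nonempty open subset, and
small open subsets admit normal maps. There \eqref{eight} shows that
\eqref{index} is the index of \cite{Q87}. In particular,
$I(X)\equiv1\pmod 8$.

\begin{lemma}\label{vanish}
Let $Y$ be a Poincar\'e complex which is $\delta$-Poincar\'e over $B$, with
$\delta$ sufficiently small. Assume that $B$ is a polyhedron or that $Y\to B$
is cell-like. Then $\bar s(Y)$ maps to zero in $\Sbar_n(B)$. In particular,
$\bar s(X)=0$ and $\bar o(X)=0$ for every generalized manifold $X$.
\end{lemma}

\begin{proof}
Form the cycle $\partial C(Y)$ over a fine triangulation of $B$ in the first
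case, and of $Y$ in the second. By hypothesis its glued complex is
contractible with control in $B$. By injectivity in (C1), the cycle has a
null-cobordism $E$, which we may take over a fine triangulation. The glued
complex of $E$ has contractible boundary, with control, so it is a
controlled $n$-dimensional quadratic Poincar\'e complex. By surjectivity in
(C1), its class in $L_n(\ZZ\pi_1B)$ is $A(z)$ for some $z$. By the
construction of the sequence in (A3), the image of $\bar s(Y)$ is
$\pm\partial A(z)=0$.
\end{proof}

\begin{lemma}\label{glue}
Let $(Q,F)$ be an $n$-dimensional Poincar\'e pair, $M$ a compact $n$-manifold
and $g:\partial M\to F$ a degree one normal map. Map the normal space
$Y=Q\cup\Cyl(g)\cup M$ to a polyhedron $B$, constantly on the rays of the
cylinder. Then $A\bar o_B(Y)=\pm\sigma(g)\in L_{n-1}(\ZZ\pi_1B)$. If $(Q,F)$ is
$\delta$-Poincar\'e over $B$, with $\delta$ sufficiently small, then
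$\bar o_B(Y)=\pm\sigma_B(g)$.
\end{lemma}

\begin{proof}
The construction $\partial C$ commutes with gluing. The pairs $(Q,F)$ and
$(M,\partial M)$ contribute contractible complexes. What remains is the
quadratic boundary of the normal pair $(\Cyl(g),F\sqcup\partial M)$, which is
the quadratic kernel of $g$ (cf.\ Ranicki~\cite[Section 7.4]{Ra81} and
\cite{KMM}). This proves the first assertion. The chain level
constructions involved are natural for inclusions. They can therefore be
performed over the dual cells of a fine triangulation of $B$, and then
their radius is bounded by a multiple of the mesh. Under the second
hypothesis the contractions are controlled too, and (C1) applies.
\end{proof}

\section{Proofs of Theorems~\ref{A} and \ref{B}(a)}\label{s3}

Let $P$ be an $n$-dimensional Poincar\'e complex. Since its homology vanishes
above degree $n$, there is an exact sequence
\begin{equation}\label{seq}
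0\to H_n(P;\LL^+)\xrightarrow{i_*}H_n(P;\LL)\xrightarrow{\deg}\ZZ\to
H_{n-1}(P;\LL^+)\xrightarrow{i_*}H_{n-1}(P;\LL).
\end{equation}
The differentials of the Atiyah--Hirzebruch spectral sequence are torsion,
so the image of $\deg$ is $d(P)\ZZ$ for an integer $d(P)\ge1$. If $f:M\to P$
is a map from a closed oriented $n$-manifold, then $f_*[E_8\otimes C(M)]$
has the same degree as $f$. Together with \eqref{index}, this gives
\begin{equation}\label{divides}
d(P)\mid\deg f,\qquad\text{and}\qquad d(X)\mid I(X)
\text{ for a generalized manifold }X.
\end{equation}
The first assertion of part (c) below is essentially contained in
\cite[Section 3]{HLWW}.

\begin{lemma}\label{d}
\begin{enumerate}
\item[(a)] If a prime $p$ divides $d(P)$, then $p$ is odd and $n\ge2p+1$.
\item[(b)] If $p$ is odd and $\langle\mathcal P^1\beta x,[P]\rangle\ne0$ for
some $x\in H^{n-2p+1}(P;\ZZ/p)$, then $p$ divides $d(P)$.
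\item[(c)] Suppose that $\bar o(P)=0$. Then $\nu_P$ has a $TOP$-reduction if
and only if $d(P)=1$. In either case it has a $PL$-reduction over the
$3$-skeleton $P^{(3)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
A prime $p$ divides $d(P)$ exactly when $[P]\in H_n(P;L_0(\ZZ))$ supports a
differential in the $p$-local spectral sequence. The spectrum $\LL_{(2)}$ is
a sum of Eilenberg--MacLane spectra, and $\LL_{(p)}\simeq KO_{(p)}$ for odd
$p$ (cf.\ Taylor and Williams~\cite{TW}). So $d(P)$ is odd.

For odd $p$, the Adams splitting shows that the differentials have lengths
$j(2p-2)+1$, $j\ge1$. Up to a unit, the first is induced by the
$k$-invariant $\beta\mathcal P^1$, and its reduction mod $p$ is dual to
$\mathcal P^1\beta$. This proves (b). If $n\le2p$, only this first
differential can be nonzero on $[P]$, and it lands in $H_0$ or $H_1$. The
group $H_0$ splits off. A nonzero element of $H_1(P;\ZZ_{(p)})$ is detected
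by a map to some $K(\ZZ/p^a,1)$, whose reduced spectral sequence collapses
because it is concentrated in odd total degrees. This proves (a).

If $\bar o(P)=0$, then by \eqref{seq} the class $o(P)$ lies in a cyclic group
of order $d(P)$. So $d(P)=1$ implies reducibility, and \eqref{divides}
gives the converse. Moreover, $o(\nu_P)$ has odd order, whereas its
restriction to $P^{(3)}$ lies in $H^3(P^{(3)};\ZZ/2)$. Hence
$\nu_P|P^{(3)}$ has a $TOP$-reduction. It lifts to $BPL$ because
$TOP/PL\simeq K(\ZZ/2,3)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
By \eqref{eight}, the map $\sigma^c$ takes values in the stated set. If this
set is empty, then so is $\NN(X)$. Suppose that it contains an element $z$.
Then $d(X)$ divides both $I(X)$ and $\deg z$, so $d(X)=1$. By
Lemmas~\ref{vanish} and \ref{d}(c), there is a degree one normal map
$f_0:M_0\to X$.

The arguments of \cite[Sections 3 and 4]{HR} apply to any such $f_0$. They
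show that every $f\in\NN(X)$ is normally bordant to a composite $f_0f'$
with $f'\in\NN(M_0)$, and that $t(f)=(f_0)_*t_0(f')$, where $t_0$ is the
normal invariant map of the manifold $M_0$. They also identify $t$ with a
Thom isomorphism followed by $S$-duality, so $t$ is bijective.

The quadratic kernel of a composite is the sum of the kernels, and the
kernel of $f'$ is obtained by gluing the cycle $t_0(f')$. Therefore
$\sigma^c(f)=\sigma^c(f_0)+i_*t(f)$. By \eqref{seq}, the map $\sigma^c$ is a
bijection onto the coset $\sigma^c(f_0)+\ker(\deg)$, which is the stated
set.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}(a)]
By \eqref{divides} and Lemma~\ref{d}(a), no prime divides $d(X)$. Now apply
Lemmas~\ref{vanish} and \ref{d}(c), and Theorem~\ref{HR}.
\end{proof}

\section{Dissection of a Poincar\'e complex}\label{s4}

From now on $n\ge7$.

\subsection*{I. Two operations}
A {\it dissection} of a polyhedron $Y$ is a finite cover by subpolyhedra
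$Y_j$, called {\it pieces}. Its {\it faces} are the intersections
$Y_\sigma=\bigcap_{j\in\sigma}Y_j$, $\sigma\ne\emptyset$. We put
$c(\sigma)=|\sigma|-1$ and
$\partial Y_\sigma=\bigcup_{\tau\supsetneq\sigma}Y_\tau$. We freely replace $Y$
by the homotopy colimit of its faces, so that away from its boundary
$Y_\sigma$ has a product neighborhood $Y_\sigma\times\Delta^{c(\sigma)}$.

If $Y$ is an $n$-dimensional normal space, transversality for $\rho$ makes
$(Y_\sigma,\partial Y_\sigma)$ a normal pair of dimension $n-c(\sigma)$. The
dissection is {\it Poincar\'e} if all these pairs are Poincar\'e. We shall
often use van Kampen's theorem in this form: if some faces and all their
intersections are connected and have the same fundamental group, then so
does their union.

When one piece is distinguished, we write $Y=Z\cup Q_0\cup\dots\cup Q_r$ and
\[
Q=\bigcup_jQ_j,\qquad F=Q\cap Z,\qquad F_\sigma=Q_\sigma\cap Z,\qquad
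\partial_0Q_\sigma=\bigcup_{\tau\supsetneq\sigma}Q_\tau,
\]
where $\sigma,\tau\subset\{0,\dots,r\}$. We also put $F_\emptyset=Z$.

\smallskip
{\it Substitution.} A {\it model} of $Q_\sigma$ is a degree one normal map
\[
(M;\partial_0M,\partial_1M)\to(Q_\sigma;\partial_0Q_\sigma,F_\sigma)
\]
from a $PL$ manifold triad, whose restriction $g$ to $\partial_0M$ is a
homotopy equivalence of pairs. It is {\it exact} if it is a homotopy
equivalence of triads. Given a model, replace $(Q_\sigma,F_\sigma)$ in the
diagram of faces by $(M,\partial_1M)$ with the mapping cylinder of $g$
attached. The two new faces are Poincar\'e. The new homotopy colimit has a
face preserving degree one normal map to $Y$, which is an equivalence on
all faces if the model is exact. In the same way one substitutes a model
$(M,\partial M)\to(Z,F)$ for $Z$.

\smallskip
{\it Transfer.} Suppose that the dissection is Poincar\'e and that an exact
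model $M$ has been substituted for $Q_\sigma$. Let $R\subset M$ be a regular
neighborhood of a subpolyhedron which contains $\partial_1M$ and meets
$\partial_0M$ only in the corner. Let $M'$ be the closure of $M\setminus R$,
and let $F'=R\cap M'$. Remove $R\times\Delta^{c(\sigma)}$ from $Q$ and add it
to $Z$. The result is a Poincar\'e dissection of the same space. Up to
homotopy, $(Q_\sigma,F_\sigma)$ becomes $(M',F')$, the face $F_\tau$ becomes
$F_\tau\cup_{F_\sigma}R$ for each $\tau\subsetneq\sigma$ (including
$F_\emptyset=Z$), and the other faces do not change.

\subsection*{II. A highly connected normal map}
The next lemma is a form of Poincar\'e transversality (cf.\
Jones~\cite{Jo}, Hausmann and Vogel~\cite{HV}, Klein~\cite{Kl}). We prove
it because we need control of the faces.

\begin{lemma}\label{rep}
Let $J$ be an $n$-dimensional normal space with $\bar o(J)=0$, dissected
into $J_0,\dots,J_r$, where $1\le r\le n-6$. Suppose that all faces are
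connected, with $\pi_1J_\sigma\cong\pi_1J$ by inclusion, and that $\nu$ has a
$PL$-reduction over each piece. Then there are a Poincar\'e dissection $Y$
and a face preserving degree one normal map $Y\to J$ such that each
$Y_\sigma\to J_\sigma$ is $\lfloor(n-c(\sigma))/2\rfloor$-connected and
$Y_{\{0,\dots,r\}}$ is a closed $PL$ manifold. The map $Y\to J$ is
$\lfloor n/2\rfloor$-connected.
\end{lemma}

\begin{proof}
Distinguish the piece $Z=J_r$, and treat the nonempty
$\sigma\subset\{0,\dots,r-1\}$ in order of decreasing size. A reduction over
$Q_\sigma$ gives, by transversality, a degree one normal map from a $PL$
triad $M$ to $(Q_\sigma;\partial_0Q_\sigma,F_\sigma)$. If $\partial_0Q_\sigma$
is nonempty, it consists of faces already treated. So it is a Poincar\'e
pair of dimension $\ge6$, whose two members have fundamental group
$\pi_1J$. By the $\pi$-$\pi$ theorem, $\partial_0M\to\partial_0Q_\sigma$ is
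normally bordant to an equivalence of pairs. Attaching this bordism to $M$
gives a model. By surgery below the middle dimension in the interior of
$\partial_1M$, and then of $M$, the maps $\partial_1M\to J_{\sigma\cup\{r\}}$
and $M\to J_\sigma$ acquire the required connectivity
\cite[Theorem 1.2]{Wa}. Substitute this model.

Finally, a reduction over $Z$ gives a normal map $(M,\partial M)\to(Z,F)$,
with boundary $g$. Since $Q\cup\Cyl(g)\cup M\to J$ is a degree one normal
map, (A1) and Lemma~\ref{glue} give $\sigma(g)=0$. So we may make $g$ a
homotopy equivalence, make $M\to J_r$ highly connected, and substitute.
The last assertion follows from the Mayer--Vietoris spectral sequence with
$\ZZ\pi_1J$ coefficients, since
$\lfloor(n-c)/2\rfloor+c\ge\lfloor n/2\rfloor$.
\end{proof}

\begin{lemma}\label{cover}
Every $n$-dimensional Poincar\'e complex $P$ is homotopy equivalent to a
polyhedron $J=J_0\cup\dots\cup J_r$, $r=\lfloor n/4\rfloor$, such that each
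piece has the homotopy type of a $3$-complex and each $J_\sigma\to J$ is
$2$-connected.
\end{lemma}

\begin{proof}
We may assume that $P$ is a simplicial complex of dimension $n$
\cite{Wa67}. Put $\pi=\pi_1P$. Map the barycentric subdivision to $\Delta^r$
by sending the barycenter of a $q$-simplex to the vertex
$\lfloor q/4\rfloor$. Let $J_j$ be the preimage of the cell dual to the
vertex $j$. It deforms onto the preimage of $j$, which has dimension
$\le3$.

In order of decreasing $|\sigma|$, attach finitely many cells of dimension
$\le2$ to $J_\sigma$, over $P$, to make it connected with fundamental group
$\pi$. A cell attached to a face is added to every face containing that
face. The enlarged union $J$ retracts to $P$ and has fundamental group
$\pi$. Hence $H_*(J,P;\ZZ\pi)$ is concentrated in degree $2$, where it is
stably free and isomorphic to $\ker(\pi_2J\to\pi_2P)$.

Let $D=\bigcap_jJ_j$. The module $\pi_2(J_j,D)=H_2(J_j,D;\ZZ\pi)$ is generated
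by the images of finitely many classes in $\pi_2J_j$. For each such class,
wedge a $2$-sphere onto $D$ and attach a $3$-cell to $J_j$ which identifies
the new sphere with that class. This does not change the homotopy type of
$J$. Now $(J,D)$ is $2$-connected, by Mayer--Vietoris. Wedge further
$2$-spheres onto $D$, mapping trivially to $P$, to make
$\ker(\pi_2J\to\pi_2P)$ free. Then kill a basis of this kernel by attaching
$3$-cells to $D$. The map $J\to P$ has become a homotopy equivalence, and
$D\to J$ is still $2$-connected. Hence so is every $J_\sigma\to J$.
\end{proof}

\subsection*{III. Absorbing the kernel}
Call a Poincar\'e dissection $Y=Z\cup Q_0\cup\dots\cup Q_r$ {\it admissible}
if the following hold:
\begin{enumerate}
\item[(i)] $r\le n-6$, and every face maps $2$-connectedly to $Y$;
\item[(ii)] every piece factors, up to homotopy, through a $3$-connected map
$L\to Y$ over which $\nu_Y$ has a $PL$-reduction.
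\end{enumerate}
Condition (ii) persists when cells of dimension $\le3$ are added to a piece.

\begin{proposition}\label{adm}
If $\bar o(P)=0$, then $P$ is homotopy equivalent to a polyhedron with an
admissible dissection.
\end{proposition}

\begin{proof}
Put $L=P^{(3)}$, $k=\lfloor n/2\rfloor$ and $r=\lfloor n/4\rfloor$. Then
$1\le r\le n-6$ and $k+1\le n-3$. The pieces in Lemma~\ref{cover} factor
through $L$, so they are reducible by Lemma~\ref{d}(c). Lemma~\ref{rep} gives
a $k$-connected degree one normal map $Y=Q_0\cup\dots\cup Q_r\to P$. The faces
of $Y$ are Poincar\'e and map $2$-connectedly to $P$, and its pieces factor
through $L$. Homology will have coefficients in $\ZZ\pi_1P$.

\smallskip
{\it Step 1. There is a finite pair $(K^+,K)$, with $\dim K\le k+1$, and a map
$K\to Y$ such that $Y\to P$ extends to a homotopy equivalence
$Y\cup_KK^+\to P$ whose restriction to $K^+$ factors through $L$.}

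By duality for the kernel, the cohomology of $(P,Y)$ with any coefficients
vanishes above degree $n-k+1\le k+2$. Attach finitely many $(k+1)$-cells
to $Y$ to kill $H_{k+1}(P,Y)$, and call the result $Y_1$. Then $H_*(P,Y_1)$ is
concentrated in degree $k+2$ and is stably free. After adding trivial
$(k+1)$-cells it is free, and attaching $(k+2)$-cells for a basis gives a
complex equivalent to $P$.

Let $E$ be a CW model of the homotopy pullback of $Y\to P\leftarrow L$. The
homotopy fiber of $Y\cup_EL\to P$ is the join of a $(k-1)$-connected space and
a $2$-connected space, so it is $(k+3)$-connected. Thus
$H_j(L,E)\to H_j(P,Y)$ is an isomorphism for $j\le k+3$, and remains so when
corresponding cells are attached to $E$ and $Y$. By the relative Hurewicz
theorem, both sets of cells above can be attached to $E$, over $L$. Take
for $K$ a finite subcomplex of $E^{(k+1)}$ to which they are attached, and
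for $K^+$ its union with these cells.

\smallskip
{\it Step 2. One can add a piece $Z$ to the dissection of $Y$ so that
$K\to Y$ deforms into $Z$, and $Z$ is obtained from $K$, up to homotopy, by
attaching cells of dimension $\le3$.}

Start with $Z=\emptyset$. By simplicial approximation over $\Delta^r$, we may
assume that the preimage $K_\sigma$ of $Q_\sigma$ has dimension
$\le k+1-c(\sigma)$. Treat the faces in order of decreasing $|\sigma|$. Let
$K'$ be the union of the $K_\sigma$ already treated. The inductive hypothesis
is that $K'$ maps to $Z$, with $K'\cap K_\tau$ mapping to $F_\tau$ for
untreated $\tau$, and that $Z$ is obtained from $K'$ by attaching cells of
dimension $\le3$. Also, all nonempty faces map $2$-connectedly to $P$.

The first face is a closed $PL$ manifold. For each later $\sigma$, the face
$F_\sigma$ is nonempty. The $\pi$-$\pi$ theorem, applied first to
$\partial_0Q_\sigma$ and then to $Q_\sigma$, gives an exact model $M$, which we
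substitute. In both cases $\dim M=n-c\ge6$, where $c=c(\sigma)$. Put
$(K_\sigma,\partial K_\sigma)\to(M,\partial_1M)$ in $PL$ general position, away
from $\partial_0M$. Its singular set has dimension at most
\[
2(k+1-c)-(n-c)\le2.
\]
Replacing the identifications on the singular set by a mapping cylinder,
we see that the union of $\partial_1M$ and the image is obtained, up to
homotopy, from $\partial_1M\cup_{\partial K_\sigma}K_\sigma$ by attaching cells
of dimension $\le3$. Add to this union the $2$-skeleton of the complement of
a collar of $\partial_0M$, and transfer a regular neighborhood $R$.

The inclusion $R\to M$ is $2$-connected. Away from $\partial_1M$, the spine of
$R$ has codimension $\ge3$, so $M'\to M$ and $F'\to R$ are $2$-connected too.
Finally, $Z$ becomes $Z\cup_{F_\sigma}R$, which is
$Z\cup_{\partial K_\sigma}K_\sigma$ with cells of dimension $\le3$ attached.
The inductive hypothesis is therefore preserved.

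\smallskip
{\it Step 3.} Put $Z^+=Z\cup_KK^+$. Then $P\simeq Q\cup_FZ^+$. The space $Z^+$
is obtained from $K^+$ by attaching cells of dimension $\le3$, so it factors
through $L$. Both $P$ and $(Q,F)$ are Poincar\'e and all fundamental groups
agree. Hence $(Z^+,F)$ is Poincar\'e by Wall~\cite[Theorem 2.1]{Wa67}, and
$Z^+\cup Q_0\cup\dots\cup Q_r$ is admissible.
\end{proof}

\section{Proof of Theorem~\ref{C}}\label{s5}

Necessity is Lemma~\ref{vanish}. We now prove sufficiency.

\subsection*{I. Improving the control}
Call a homotopy equivalence $Y\to B$ of finite polyhedra
{\it $\delta$-admissible} if it is $(\delta,3)$-connected and $Y$ has an
admissible dissection whose faces are all $\delta$-Poincar\'e over $B$ and map
$(\delta,2)$-connectedly to $B$.

\begin{proposition}\label{step}
\begin{enumerate}
\item[(a)] Let $Y$ have an admissible dissection, and let $\bar s(Y)=0$. For
every metric on $Y$ and every $\eta>0$, there is an $\eta$-admissible map
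$Y'\to Y$. If $\eta$ is small, there is an integer $I_0$ such that
$I(Y')$ can be chosen to be $I_0+8\deg z$, for any $z\in H_n(Y;\LL)$ with
$A(z)=0$.
\item[(b)] Given $B$ and $\eps>0$, there is $\delta>0$ with the following
property. For every $\delta$-admissible $Y\to B$, every metric on $Y$ and
every $\eta>0$, there is an $\eta$-admissible map $Y'\to Y$ which is an
$\eps$-equivalence over $B$.
\end{enumerate}
In both cases one can take $\dim Y'=n$.
\end{proposition}

\begin{proof}
We prove both parts together, using two scales. {\it Coarse} control is
measured in $B$, with a bound which depends only on $B$, $n$ and $\delta$ and
tends to $0$ with $\delta$. In part (a), ``coarse'' means uncontrolled.
{\it Fine} control is measured in $Y$, with a bound which we may prescribe.
The number of operations below is bounded in terms of $n$. Their
thresholds depend only on $n$ and the control space, so both sets of bounds
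can be chosen in advance, starting from the last operation. We choose the
fine bounds so that fine control implies coarse control.

Start with $Y'=Y$ and the identity map. We modify the dissection
$Y'=Z\cup Q_0\cup\dots\cup Q_r$ and the map $Y'\to Y$. At all times the map is a
coarse equivalence and the dissection is admissible. In part (b) the faces
also remain coarsely Poincar\'e, with coarsely $2$-connected maps to $B$.

\smallskip
{\it Step 1: the faces of $Q$.} In order of decreasing $|\sigma|\ge1$, we
arrange that
\begin{enumerate}
\item[($*$)] the triad $Q_\sigma$ is finely Poincar\'e, the maps $Q_\sigma\to Y$
and $F_\sigma\to Y$ are finely $2$-connected, and $F_\sigma\to Q_\sigma$ is
finely $3$-connected.
\end{enumerate}
A reduction over $Q_\sigma$ gives a normal map from a $PL$ triad $M$ of
dimension $m=n-c(\sigma)\ge6$. By ($*$) for the earlier faces, (C4) applies
over $Y$ to $\partial_0M\to\partial_0Q_\sigma$. So we can make this map a fine
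equivalence of pairs. Next apply the coarse $\pi$-$\pi$ theorem rel
$\partial_0M$. We obtain an exact model which is a coarse equivalence, and we
substitute it. The new $Q_\sigma$ is a manifold together with the cylinder of
a fine equivalence. It is therefore finely Poincar\'e, and remains so after
any change of the map $M\to Y$ rel $\partial M$.

The map $M\to Y$ is coarsely $2$-connected. In part (a) this is
admissibility. In part (b) it follows from (E1), since $Y\to B$ is
$(\delta,3)$-connected. By (C5), a coarse homotopy rel $\partial M$ makes
$M\to Y$ finely $2$-connected. Extend this homotopy to $Y'$, keeping the
earlier faces fixed.

Take a fine triangulation of $M$. Let $R$ be a thin regular neighborhood of
the union of $\partial_1M$ and the $3$-skeleton of the complement of a thin
collar of $\partial_0M$. Then $M'$ is built on $F'$ from fine handles of index
$\ge4$, and $R$ is built on $F'$ from fine handles of index $\ge m-3\ge3$.
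So $F'\to M'$ and $R\to M$ are finely $3$-connected, and $M'\to M$ is finely
$2$-connected. Transferring $R$ gives ($*$) for $\sigma$.

This transfer does not affect the earlier faces. The faces
$F_\tau\cup_{F_\sigma}R$, $\tau\subsetneq\sigma$, keep their coarse properties by
gluing. The piece $Z$ acquires only cells of dimension $\le3$, so the
dissection remains admissible.

\smallskip
{\it Step 2: the piece $Z$.} By gluing, $(Q,F)$ is now finely Poincar\'e,
$F\to Y$ is finely $2$-connected, and $F\to Q$ is finely $3$-connected. A
reduction over $Z$ gives a normal map $h:(M,\partial M)\to(Z,F)$. Let $g$ be
its boundary. We claim that
\[
\sigma_Y(g)=0\in H_{n-1}(Y;\LL).
\]
In part (b), its image $\sigma_B(g)$ vanishes because $g$ bounds $h$, and
$Y\to B$ is a homotopy equivalence. In part (a), the space
$V=Q\cup\Cyl(g)\cup M$ has a degree one normal map to $Y$. So
Lemma~\ref{glue} gives $\pm\sigma_Y(g)=\bar o_Y(V)=\bar o(Y)=0$.

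By (C2), after attaching a normal bordism to $M$ we may assume that $g$ is a
fine equivalence. Then $h$ has a coarse obstruction $\theta$ rel boundary.
We claim that $\theta$ is the image of some $w\in H_n(Y;\LL)$. In part (b)
this holds because $\theta\in H_n(B;\LL)\cong H_n(Y;\LL)$. In part (a),
$\theta\in L_n(\ZZ\pi_1Y)$ is the obstruction of $V\to Y$, and $V$ is now
finely Poincar\'e. By (A3), Lemma~\ref{vanish} and $\bar s(Y)=0$, we have
$\partial\theta=0$. So $\theta=A(w)$.

Use (C3) over $Y$ to attach to $\partial M$ a normal bordism with obstruction
$-w$. The new $g$ is again a fine equivalence, and the new $h$ has zero
coarse obstruction. Do surgery rel boundary to make $h$ a coarse
equivalence, and substitute. Now $Z=M\cup\Cyl(g)$ is finely Poincar\'e.

\smallskip
{\it Step 3: connectivity.} Since $F\to Q$ is finely $3$-connected and $g$ is a
fine equivalence, the inclusion $M\to Y'$ is finely $3$-connected. This
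remains true after any change of $M\to Y$ rel $\partial M$. As $Y'\to Y$ is a
coarse equivalence, $M\to Y$ is coarsely $3$-connected. Since $n\ge7$, (C5)
makes it finely $3$-connected by a coarse homotopy rel $\partial M$. By (E2),
the map $Y'\to Y$ is then finely $3$-connected, so it is $\eta$-admissible.
Every face has been replaced by a $PL$ manifold of its formal dimension with
a mapping cylinder attached. Taking the gluing maps simplicial, we get
$\dim Y'=n$.

Finally, in part (a) we may realize $-w+z$ instead of $-w$, for any
$z\in\ker A$. By \eqref{eight} this changes $I(V)$ by $8\deg z$. The later
surgeries and homotopies in $M$ are fine Poincar\'e bordisms, so they do not
change the index.
\end{proof}

\subsection*{II. The limit}
Suppose that $\bar s(P)=0$. By Proposition~\ref{adm}, there is a polyhedron
$Y_0\simeq P$ with an admissible dissection. Embed it in $\RR^N$, with
$N\ge2n+1$. Fix a small $\eps>0$ and put $\eps_i=2^{-i}\eps$. The letter $C$
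will denote constants independent of $i$ and $\eps$.

Suppose that $Y_i\subset\RR^N$ has been constructed. Choose a regular
neighborhood $W_i$, contained in $W_{i-1}$ if $i>0$, which has an
$\eps_i$-deformation retraction onto $Y_i$. Let $\delta_i\le\eps_i$ be given
by Proposition~\ref{step}(b) for $B=Y_i$ and $\eps_i$. Proposition~\ref{step}
provides a $\delta_i$-admissible map
\[
p_i:Y_{i+1}\to Y_i.
\]
For $i=0$ we use part (a). For $i>0$ we apply part (b) to $p_{i-1}$, so $p_i$
is an $\eps_{i-1}$-equivalence over $Y_{i-1}$. By general position, embed
$Y_{i+1}$ in the interior of $W_i$ by a $PL$ map which is $\eps_i$-homotopic
to $p_i$ in $W_i$. This completes the induction.

For $i>0$, the embedding of $Y_i$ is $\eps_{i-1}$-close to $p_{i-1}$. Hence
$p_i$ is a $C\eps_i$-equivalence as measured in $\RR^N$, and so is the
inclusion $W_{i+1}\subset W_i$. By homotopy extension, there is a strong
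deformation retraction of $W_i$ onto $W_{i+1}$ with tracks of diameter
$\le C\eps_i$. Since $\sum\eps_i<\infty$, the concatenation of these
deformations converges uniformly. For each $i>0$ we obtain a strong
deformation retraction, with tracks of diameter $\le C\eps_i$, of $W_i$ onto
\[
X=\bigcap_jW_j.
\]
Thus $X$ is a compact ENR, homotopy equivalent to $P$. Moreover, $X$ is
$C\eps_i$-equivalent over $\RR^N$ to $Y_i$, which is $C\eps_i$-Poincar\'e over
$\RR^N$.

Let $x\in X$, and let $U_a$ be the open ball of radius $a$ about $x$. Consider
\[
\cap[X]:H^{n-j}(X\cap U_b)\to H_j(X,X\setminus U_a),\qquad 0<a<b.
\]
The corresponding maps for $Y_i$ have inverses after decreasing the radii
by $C\eps_i$. The controlled equivalences transport these inverses to $X$,
with a further decrease of $C\eps_i$. Since $i$ is arbitrary, we get an
isomorphism of direct limits as $b\to0$. By local contractibility, the limit
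on the left is the cohomology of a point. The limit on the right is
$H_j(X,X\setminus\{x\})$. So $X$ is a generalized $n$-manifold, and
Theorem~\ref{C} is proved.\qed

\smallskip
If $\eps$ is small enough for (C1) to apply over $Y_0$, then $X$ and $Y_1$
define the same class in \eqref{index}, so $I(X)=I(Y_1)$. By
Proposition~\ref{step}(a), we have proved slightly more.

\smallskip
{\bf Summary:} If $n\ge7$ and $\bar s(P)=0$, there is an integer $I_0$ such
that every element of
\begin{equation}\label{coset}
I_0+8\deg\bigl(\ker(A:H_n(P;\LL)\to L_n(\ZZ\pi_1P))\bigr)
\end{equation}
is the index of a generalized manifold homotopy equivalent to $P$.

\section{Proof of Theorem~\ref{B}(b)}\label{s6}

\begin{lemma}\label{ex}
For every odd prime $p$ and every $n\ge2p+1$, there is a simply connected
$n$-dimensional Poincar\'e complex $P$ with $\bar s(P)=0$ and $d(P)=p$.
\end{lemma}

\begin{proof}
Let $S=S^{2p-2}\cup_pe^{2p-1}$. Let $\nu:S\to BSG$ extend the element
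$\alpha_1\in\pi_{2p-2}(BSG)=\pi^s_{2p-3}$ of order $p$. Its Thom spectrum is
\[
T=S^0\cup_{\alpha_1}e^{2p-2}\cup_pe^{2p-1}.
\]
At the prime $2$ this is the sphere spectrum, and $L_{-1}(\ZZ)=0$. Since
$\bar o(\nu)\in\LL^1(T)$ is annihilated by $8$, it vanishes.

The mod $p$ cohomology of $T$ has the basis $U$, $\mathcal P^1U$,
$\beta\mathcal P^1U$. So at $p$ the cofiber of the Thom class $U:T\to H\ZZ$ has
its bottom cell in dimension $4p-4$. Put $m=n-2p+1\ge2$ and $K=K(\ZZ/p,m)$.
Since $n<m+4p-4$, the map
\[
U_*:\pi_n(K_+\wedge T)\to H_n(K;\ZZ)
\]
is onto. The fundamental class $\iota$ of $K$ satisfies
$\beta\mathcal P^1\beta\iota\ne0$, by Cartan's computation of $H^*(K;\ZZ/p)$. A
mod $p$ class which vanishes on all integral homology classes is the
reduction of an integral class. Hence $\mathcal P^1\beta\iota$ is nonzero on
$U_*\rho$ for some $\rho\in\pi_n(K_+\wedge T)$.

Replace $K$ by a simply connected finite subcomplex which carries $\rho$.
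Then $J=K\times S$, with $\rho$ and the pullback of $\nu$, is a normal space
with $\bar o(J)=0$. The space $S$ is the suspension of a simply connected
Moore space. Its two cones give a dissection $J=J_0\cup J_1$ with simply
connected faces, and $\nu$ is trivial on both pieces. Lemma~\ref{rep} gives
a simply connected Poincar\'e complex $P$ with a degree one normal map to
$J$.

Since $\nu_P$ is pulled back from $S$, we have $\bar o(P)=0$. The map $A$ is
onto for simply connected spaces, so $\bar s(P)=0$ by (A3). The image of
$[P]$ in $H_n(K;\ZZ)$ is $U_*\rho$, so $p\mid d(P)$ by Lemma~\ref{d}(b).
Conversely, the identity of a mod $p$ Moore spectrum has order $p$. So there
is a map $T\to S^0$ of degree $p$ on the bottom cell. The $S$-dual of
$P^{\nu_P}\to T\to S^0$ is a stable map $S^n\to P_+$ of degree $p$. Hence
$d(P)\mid p$.
\end{proof}

Now let $I\in1+8\ZZ$, and let $p$ be a prime divisor of $I$ with $n\ge2p+1$.
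Take $P$ as in Lemma~\ref{ex}. The map $A$ is the projection of $H_n(P;\LL)$
onto the summand $H_n(\mathrm{pt};\LL)$, on which $\deg$ vanishes. Therefore
$\deg(\ker A)=p\ZZ$, and the set \eqref{coset} is $I_0+8p\ZZ$.

The integer $I_0$ is the index of a generalized manifold homotopy
equivalent to $P$. So $I_0\equiv1\pmod8$, and $p\mid I_0$ by \eqref{divides}.
Hence $I\equiv I_0\pmod{8p}$, and there is a generalized manifold $X\simeq P$
of index $I$. By \eqref{divides}, every map to $X$ from a closed oriented
$n$-manifold has degree divisible by $p$.\qed

\section{Epilogue}\label{s7}

In \cite[Section 5]{HR} it is asked whether the controlled surgery
obstruction associated with a $UV^1$-map $q:X\to B$ equals $q_*i_*t$. When $B$
is a compact ENR and a base point $f_0$ exists, Theorem~\ref{A} and
naturality give
\[
\sigma_B=q_*i_*t+q_*\sigma^c(f_0).
\]
So the answer is affirmative exactly when the obstruction of $f_0$ over $B$
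vanishes. If $q$ is the identity and $I(X)\ne1$, no base point has this
property, by \eqref{eight}.

Theorem~\ref{C} concerns existence, in the oriented case and up to homotopy
equivalence. We have not proved the other half of the main theorem of
\cite{BFMW} for nonreducible $P$, namely the classification of the
realizations up to $s$-cobordism. This would require a version of
Sections~\ref{s4} and \ref{s5} relative to a boundary which is itself a
nonreducible generalized manifold.

\end{document}
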